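\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\un}{\mathrm{un}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\thn}{\mathrm{th}}
\newcommand{\di}{\,\mathrm d}

\begin{document}
\title{Jones-Type Flatness and Additive Energy:\\
Projections and Sumsets at the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
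\maketitle

\begin{abstract}
We bound the additive energy of an arbitrary measure of $d$-growth in
terms of its multiscale least squares errors. If the squared errors
between scales $1$ and $\delta$ add up to at least $\Lambda$ at every
point, then the energy at scale $\delta$ beats the trivial bound by a
factor $\exp(-c\Lambda^{1/14})$, however sparsely the errors are
spread among the scales. The underlying structure theorem has two
endpoint consequences. First, almost every projection of such a
measure onto a $d$-plane has its Fourier transform in $L^p$ for all
$p>2$. By the Besicovitch--Federer theorem this fails for $p=2$.
Second, the sum of any two compact sets of positive $\cH^d$ measure
carries a measure of finite Menger-type curvature on which all smooth
odd singular integrals are bounded. In particular, the sum of two
planar compact sets of positive length has positive analytic capacity
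and positive Favard length. These conclusions fail as soon as the
growth condition is weakened by a factor tending to infinity.
\end{abstract}

\noindent AMS Subject Classification (2020): 28A75, 28A78, 42B10,
42B20, 11B30\\ \\
\noindent Keywords: least squares $d$-planes, Jones-type flatness,
Menger-type curvature, additive energy, orthogonal projections,
analytic capacity.

\section{Introduction}
We show that a $d$-dimensional measure with additive structure must be
flat, in the sense of Jones' square function, and we use this to study
projections and sumsets in the critical dimension.

Our first motivation is the work of Lerman and
Whitehouse~\cite{LW1,LW2}. They compared the least squares errors of a
$d$-regular measure with Menger-type curvatures of simplices, and
asked how these relate to the Riesz transform and to measures that are
not regular. For regular measures the question about the Riesz
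transform is the David--Semmes problem. It was solved for $d=1$
in~\cite{MMV} and in codimension one in~\cite{NTV}, and a solution in
the remaining cases is announced in~\cite{OAI}. For measures which
only satisfy an upper growth bound, a weighted sum of least squares
errors still controls singular integrals and capacities~\cite{AT,GS}.
One therefore wants conditions on a set which force this sum to be
finite.

The second motivation is projection theory. If a compactly supported
measure has growth exponent $s>d$, then almost all of its projections
onto $d$-planes have $L^2$ densities~\cite[Chapter~9]{Mat}, and sharper
integrability is known~\cite{DOV}. At $s=d$ the conclusion breaks
down, since a purely unrectifiable set of finite $\cH^d$ measure has
null projections almost surely. We show that on the Fourier side it
breaks down only by a power of a logarithm.

The two topics meet in Vitushkin's question of whether positive Favard
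length implies positive analytic capacity (see~\cite{CT,CDD}). We do
not settle that question, nor the Riesz transform problem for
non-regular measures. We prove that both quantities are positive for
every sum of two compact sets of positive length, and we prove the
analogous statements in all dimensions.

\subsection*{Basic Setting}
We work in $\RR^D$ with an exponent $0<s<D$, which is written $d$ when
it is an integer. The class $\cM_s$ consists of the Borel measures of
total mass $\|\mu\|\le1$ such that
$$\mu(B(x,t))\le t^s\quad\text{for all }x\in\RR^D\text{ and }t>0.$$
No lower bound is assumed. The class is closed under restriction,
translation and convolution. By Frostman's lemma, a compact set
supports a nonzero member of $\cM_s$ if and only if it has positive
$\cH^s$ measure. For $j\in\ZZ$ we write
$\theta_\mu(x,j)=2^{js}\mu(B(x,2^{-j}))$.

\subsection*{Additive Energy via Least Squares Errors}
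For $\mu\in\cM_d$, the scaled least squares error and the truncated
Jones function are
$$\beta_\mu^2(x,j)=\inf_{d\text{-planes }\Pi}2^{j(d+2)}
\int_{B(x,2^{-j})}\dist(y,\Pi)^2\di\mu(y),\qquad
J_\mu(x,n)=\sum_{j=0}^n\beta_\mu^2(x,j).$$
Note that $\beta_\mu^2\le\theta_\mu\le1$. With
$\hat\mu(\xi)=\int e^{-2\pi ix\cdot\xi}\di\mu(x)$, the normalized
additive energy of $\mu\in\cM_s$ is
$$\cE_n(\mu)=2^{n(s-D)}\int_{|\xi|\le2^n}|\hat\mu(\xi)|^4\di\xi\,.$$
It is comparable to $2^{ns}\mu^4\{|x_1+x_2-x_3-x_4|\le2^{-n}\}$ and is
trivially bounded by a constant.

\begin{theorem}\label{thm:energy}
There exist $C,c>0$, depending only on $D$, with the following
property. If $\mu,\sigma\in\cM_d$, $n\ge0$, and
$J_\sigma(x,n)\ge\Lambda$ for $\mu$-a.e.\ $x$, then
$$\cE_n(\mu)\le C\exp\big(-c\Lambda^{1/14}\big).$$
\end{theorem}

One may take $\mu$ to be the restriction of $\sigma$ to
$\{J_\sigma(\cdot,n)\ge\Lambda\}$. The essential feature is that the
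bound does not involve $n$. For a $d$-regular $\sigma$, each term of
$J_\sigma$ is comparable to a normalized integral of squared
Menger-type curvature over well-scaled
simplices~\cite[Proposition~1.1 and Theorem~1.1]{LW2}. In that case
the theorem says that accumulated curvature destroys additive
structure.

\subsection*{Projections at the Critical Dimension}
Let $\gamma$ be the invariant probability measure on the set of
$d$-dimensional linear subspaces $V\subset\RR^D$, and let $\pi_V$ be
the orthogonal projection onto $V$. The Fourier transform of the
projected measure $\pi_V\mu$ is the restriction of $\hat\mu$ to $V$.
Let $\Psi(t)=t^2(\log(e/t))^{-23}$ for $0<t\le1$, and $\Psi(0)=0$.

\begin{theorem}\label{thm:proj}
There exists $C=C(D)$ such that for all $\mu\in\cM_d$ and
$\lambda\ge2$,
$$\gamma\Big\{V:\int_V\Psi(|\hat\mu(\xi)|)\di\xi>\lambda\Big\}
\le C\,\frac{\log\lambda}{\lambda}\,.$$
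In particular, for $\gamma$-a.e.\ $V$ the Fourier transform of
$\pi_V\mu$ belongs to $L^p(V)$ for every $p>2$.
\end{theorem}

Since $\hat\mu$ is uniformly continuous, it follows that it tends to
zero along almost every $V$. By H\"older's inequality, almost every
projection of a convolution of two members of $\cM_d$ has an $L^2$
density, and for three members it has a continuous density.

\subsection*{Sumsets and their Menger-type Curvature}
\begin{theorem}\label{thm:conv}
If $\mu,\nu\in\cM_d$, $\rho=\mu*\nu$ and $\epsilon>0$, then
$$U(z):=\sum_{j\ge0}\beta_\rho^2(z,j)\,\theta_\rho(z,j)^\epsilon<\infty
\quad\text{for $\rho$-a.e.\ }z.$$
More precisely, $\rho\{U>\lambda\}\le
C(D,\epsilon)\,\lambda^{-1}(\log\lambda)^{14}$ for all $\lambda\ge2$.
\end{theorem}

For a simplex $X=(x_0,\dots,x_{d+1})$ we use the following curvature
from~\cite[Subsection~6.1.1]{LW2}:
$$c^2_{\mathrm{vol}}(X)=
\frac{|(x_1-x_0)\wedge\dots\wedge(x_{d+1}-x_0)|^2}{\diam(X)^{(d+1)(d+2)}}\,.$$
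We call a kernel $K$ admissible if it is odd, $C^2$ away from the
origin, and satisfies $|\nabla^iK(x)|\le C|x|^{-d-i}$ for $i=0,1,2$.

\begin{corollary}\label{cor:sum}
Let $E_1,E_2\subset\RR^D$ be compact sets of positive $\cH^d$ measure.
\begin{enumerate}
\item[(a)] $\cH^d(\pi_V(E_1+E_2))>0$ for $\gamma$-a.e.\ $V$.
\item[(b)] $E_1+E_2$ supports a nonzero $\sigma\in\cM_d$ such that
$\int c_{\mathrm{vol}}^2\di\sigma^{d+2}<\infty$ and every singular
integral with an admissible kernel is bounded on $L^2(\sigma)$.
\item[(c)] If $d=D-1$, then $E_1+E_2$ has positive Lipschitz harmonic
capacity. If $D=2$, it has positive analytic capacity.
\end{enumerate}
\end{corollary}

For non-integer exponents there are no flat measures, and the
statement is simpler.

\begin{theorem}\label{thm:frac}
If $s\notin\ZZ$, $p>2$ and $\mu\in\cM_s$, then
$\int|\hat\mu(\xi)|^p|\xi|^{s-D}\di\xi\le C(D,s,p)$. Consequently, the
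convolution of two members of $\cM_s$ has finite Riesz $s$-energy, and
the sum of two compact sets of positive $\cH^s$ measure has positive
Riesz $s$-capacity.
\end{theorem}

\subsection*{Inverse Theorems and Related Methodology}
The closest earlier results are of two kinds. The inverse theorems of
Hochman~\cite{Hoc} and Shmerkin~\cite{Shm} show that a measure which
gains little under convolution looks like a subspace at most scales.
They lead to flattening theorems for measures that are uniformly
non-flat~\cite{RS,Kha}. As stated, they allow a small proportion of
exceptional scales and an exponential loss in the number of scales, so
they do not detect the critical dimension. The papers of Dyatlov and
Zahl~\cite{DZ} and of Cladek and Tao~\cite{ClT} give power savings for
the additive energy of regular sets of non-integer dimension.

The idea of applying Sanders' form of Freiman's theorem~\cite{San} to
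fractal measures is taken from~\cite{DZ}. What we add is a description
of a generalized arithmetic progression at all scales at once. Apart
from a number of scales which depends only on the energy, a measure of
$s$-growth on the progression either has negligible density or lies on
parallel $d$-planes. The flat ranges can be arbitrarily long, and the
rest of the work is to sum over them. For this we use three familiar
tools: a Carleson-type embedding, an energy restricted to a cone of
directions as in~\cite{CT}, and entropy increments combined with
Pinsker's inequality.

\subsection*{Organization of the Paper}
Section~\ref{sec:notation} fixes notation and quotes the results from
additive combinatorics. Section~\ref{sec:pieces} proves the structure
theorem. Sections~\ref{sec:energy}, \ref{sec:proj} and~\ref{sec:conv}
prove Theorems~\ref{thm:energy}, \ref{thm:proj} and~\ref{thm:conv},
the last together with Corollary~\ref{cor:sum}.
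Section~\ref{sec:other} proves Theorem~\ref{thm:frac} and shows that
the hypotheses are sharp. Section~\ref{sec:open} lists some questions.

\section{Basic Notation and Definitions}\label{sec:notation}
\subsection{Notational Conventions}
Constants $C,c>0$, and those implied by $\lesssim$ and $\approx$,
depend only on $D$ and $s$ unless we say otherwise. Balls are closed.
We refer to the integer $j$ as the scale corresponding to the length
$2^{-j}$, and $[a,b]$ denotes an interval of integers when $a,b$ are
scales. The half-open dyadic cubes of side $2^{-j}$ form the family
$\cD_j$, and $3Q$ is the closed concentric cube of triple side. We let
$\cN_j(F)$ be the number of cubes of $\cD_j$ that meet $F$.

\subsection{Elementary Properties of Energies}
Put $\|\mu\|_{p,j}^p=2^{j(s-D)}\int_{|\xi|\le2^j}|\hat\mu|^p$, so that
$\cE_j(\mu)=\|\mu\|_{4,j}^4=\|\mu*\mu\|_{2,j}^2$.

\begin{lemma}\label{lem:basic}
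For finite positive measures $\mu,\sigma$ and a fixed integer $h\ge0$,
\begin{gather}
\|\mu\|_{2,j}^2\approx2^{js}\sum_{Q\in\cD_j}\mu(Q)^2\approx
\int\theta_\mu(x,j)\di\mu(x),\label{eq:l2}\\
\int\theta_\sigma(x,j-h)\di\mu(x)\lesssim_h
\|\sigma\|_{2,j}\|\mu\|_{2,j}.\label{eq:cross}
\end{gather}
\end{lemma}
\begin{proof}
Let $\varphi\ge0$ be bounded, rapidly decreasing, and bounded below
near $0$. Then $\iint\varphi(2^j(x-y))\di\mu\di\mu\approx_\varphi
\sum_Q\mu(Q)^2$. The upper bound is the Cauchy--Schwarz inequality,
and the lower bound follows by cutting each $Q$ into boundedly many
smaller cubes. For \eqref{eq:l2}, apply this to the indicator of the
unit ball, to a Gaussian, and to a $\varphi$ with
$0\le\hat\varphi\le1_{B(0,1)}$. Then \eqref{eq:cross} follows from
\eqref{eq:l2} and the Cauchy--Schwarz inequality.
\end{proof}

In particular, $\mu'\le\mu$ implies $\cE_j(\mu')\lesssim\cE_j(\mu)$.
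For $\mu,\nu\in\cM_s$ and $2\le p\le4$ we also have
\begin{equation}\label{eq:small}
\|\mu\|_{p,j}^p\lesssim\|\mu\|^{p-1}\sup_x\theta_\mu(x,j),\qquad
\theta_{\mu*\nu}(z,j)\le\min\big(\|\mu\|,\ \sup_x\theta_\mu(x,j)\big).
\end{equation}

\subsection{Results from Additive Combinatorics}\label{sub:add}
Let $K\ge2$, and let $A_0,A$ be finite nonempty subsets of a
torsion-free abelian group. Write $E(A_0)$ for the number of solutions
of $a_1+a_2=a_3+a_4$ in $A_0$.
\begin{itemize}
\item Balog--Szemer\'edi--Gowers~\cite{TV}: if
$E(A_0)\ge|A_0|^3/K$, then some $A\subset A_0$ satisfies
$|A|\ge K^{-C}|A_0|$ and $|A+A|\le K^C|A|$.
\item Pl\"unnecke--Ruzsa~\cite{TV}: if $|A+A|\le K|A|$, then
$|3A-2A|\le K^5|A|$.
\item Sanders~\cite[Theorem~1.1]{San}: if $|A+A|\le K|A|$, then
$2A-2A$ contains a progression
$P=\{\sum_{i\le r}z_iv_i:z_i\in\ZZ,\ |z_i|\le M_i\}$ with
$r\le C(\log K)^6$ and $|P|\ge\exp(-C(\log K)^7)|A|$.
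\end{itemize}

\section{On Measures of Large Additive Energy}\label{sec:pieces}
\subsection{Pieces and their Scales}
For an integer $k\ge1$ let $L=L_k=C_0k^7$, where $C_0=C_0(D,s)\ge1$ is
chosen below. A \emph{piece of level $k$ and depth $n$} is a measure
$m\in\cM_s$ with $\|m\|\ge e^{-L}$, carried by a Borel set $F$,
together with a partition of $[0,n]$ as follows. There are at most
$CL^2$ \emph{break} scales, among them $0$ and $n$. The other scales
form at most $CL$ maximal intervals, each of which is labeled
\emph{thin} or \emph{flat}. The thin scales satisfy
\begin{equation}\label{eq:thin}
\sum_{j\text{ thin}}\ \sup_x\theta_m(x,j)\le e^{-2L}.
\end{equation}
Flat intervals occur only if $s=d$ is an integer. Each flat interval
$[a,b]$ comes with a $d$-dimensional linear subspace $W$ such that
\begin{gather}
\dist(x-x',W)\le2^{-b}\quad\text{for all }x,x'\in F\text{ with }
|x-x'|\le\sqrt D\,2^{-a},\label{eq:flat1}\\
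m(B(x,2^{-b}))\le e^L\,2^{-(b-a)d}/\cN_a(F)\quad\text{for all }x.
\label{eq:flat2}
\end{gather}

\begin{proposition}\label{prop:piece}
If $\mu\in\cM_s$, $n\ge0$ and $\cE_n(\mu)\ge2^{-k}$, then there is a
Borel set $F$ such that $\mu|_F$ is a piece of level $k$ and depth
$n$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:piece}}
Part~I finds a progression that captures a part of $\mu$. Part~II
describes this progression scale by scale.

\subsubsection{Part I of the Proof}
Let $K=2^k$. Call $Q\in\cD_n$ heavy if $\mu(Q)>c_0K^{-1}2^{-ns}$. If
$c_0$ is small, then by \eqref{eq:small} the restriction of $\mu$ to
the other cubes has energy at most $1/(16K)$. By the triangle
inequality in $L^4$, the restriction to the heavy cubes has energy at
least $1/(16K)$.

Let $A_0\subset2^{-n}\ZZ^D$ be the set of lower corners of the heavy
cubes, so that $|A_0|\lesssim K2^{ns}$. Each cube has mass
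$\lesssim2^{-ns}$, and for every $v$ the equation $a_1+a_2-a_3-a_4=v$
has at most $E(A_0)$ solutions in $A_0$. Hence \eqref{eq:l2} gives
$K^{-1}\lesssim2^{-3ns}E(A_0)$. It follows that
$E(A_0)\ge K^{-C}|A_0|^3$ and, because $E(A_0)\le|A_0|^3$, that
$|A_0|\ge K^{-C}2^{ns}$.

Subsection~\ref{sub:add} now provides $A\subset A_0$ and a symmetric
progression $P\subset2A-2A$ of rank $1\le r\le Ck^6$ such that
$$e^{-Ck^7}2^{ns}\le|P|\le|A+P|\le K^C|A|\le K^{C'}2^{ns}.$$
Since $\sum_{x\in A+P}|A\cap(x+P)|=|A||P|$, some $x_0$ satisfies
$|A\cap(x_0+P)|\ge K^{-C}|P|$. Let $F$ be the union of the cubes whose
corners lie in $A\cap(x_0+P)$, and let $m=\mu|_F$. These cubes are
heavy, so $\|m\|\ge e^{-Ck^7}$.

Write $P=\phi(\ZZ^r\cap\mathcal B)$, where $\phi:\RR^r\to\RR^D$ is
linear and $\mathcal B=\prod_i[-M_i,M_i]$ is a real box with integer
$M_i$. For integers $t\ge1$ put $P_t=\phi(\ZZ^r\cap t\mathcal B)$. The
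set $\ZZ^r\cap t\mathcal B$ is covered by $t^r$ translates of
$\ZZ^r\cap\mathcal B$, and therefore
\begin{equation}\label{eq:size}
|P_{r+4}|\le(r+4)^r|P|\le e^{Ck^7}2^{ns}.
\end{equation}

\subsubsection{Part II of the Proof}
For $0\le j\le n$ define
$$\Gamma_j=\operatorname{span}\{z\in\ZZ^r\cap2\mathcal B:
|\phi z|\le2^{-j}\},\qquad
\mathcal C_j=\phi(\Gamma_j\cap2\mathcal B).$$
The set $\mathcal C_j$ is compact, convex and symmetric. By John's
theorem there is a possibly degenerate centered ellipsoid with
$\mathcal O_j\subset\mathcal C_j\subset\sqrt D\,\mathcal O_j$, and we
choose it to depend only on $\Gamma_j$. Let $W_j$ be the span of its
semi-axes of length at least $2^{-j}$.

The spaces $\Gamma_j$ decrease with $j$, and $W_j$ increases as long as
$\Gamma_j$ is constant. Hence $[0,n]$ splits into at most $(r+1)(D+1)$
intervals on which both are constant. Fix such an interval $[a_0,b_0]$
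with $2^{b_0-a_0}\ge2\sqrt D$. We drop the subscript $j$ from these
objects and put $q=\dim W$. We make three observations.

First, suppose that $x,x'\in F$ and $|x-x'|\le2^{-a_0-1}$. The corners
of their cubes differ by $\phi z$ for some
$z\in\ZZ^r\cap2\mathcal B$, and $|\phi z|\le2^{-a_0}$. Thus
$\phi z\in\mathcal C$. The semi-axes of $\mathcal O$ orthogonal to $W$
are shorter than $2^{-b_0}$, so
\begin{equation}\label{eq:near}
\dist(x-x',W)\le2\sqrt D\,2^{-b_0}.
\end{equation}

Second,
\begin{equation}\label{eq:dense}
\text{every }w\in W\text{ with }|w|\le2^{-a_0}\text{ lies within }
r2^{-b_0}\text{ of }P_{r+2}.
\end{equation}
Indeed, $w\in\mathcal O$, so $w=\phi y$ with
$y\in\Gamma\cap2\mathcal B$. The space $\Gamma=\Gamma_{b_0}$ has a
basis of vectors $z_i\in\ZZ^r\cap2\mathcal B$ with
$|\phi z_i|\le2^{-b_0}$. Rounding the coordinates of $y$ in this basis
to the nearest integers gives $z\in\ZZ^r\cap(r+2)\mathcal B$ with
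$|\phi z-w|\le r2^{-b_0}$.

Third, if $a_0\le a\le j\le b_0-\log_2r$, then for all $x$
\begin{equation}\label{eq:count}
m(B(x,2^{-j}))\le e^{Ck^7}\,2^{-(j-a)q}/\cN_a(F).
\end{equation}
To see this, we form three sets.
\begin{itemize}
\item $S_1$ is a maximal $10\sqrt D\,2^{-a}$-separated subset of $P$,
so that $|S_1|\gtrsim\cN_a(F)$.
\item $S_2$ is a $10\sqrt D\,2^{-j}$-separated subset of
$P_{r+2}\cap B(0,2^{1-a})$ with $|S_2|\gtrsim2^{(j-a)q}$. It is
obtained by applying \eqref{eq:dense} to a maximal
$12\sqrt D\,2^{-j}$-separated subset of $W\cap B(0,2^{-a})$.
\item $S_3$ consists of the $p\in P$ for which the cube
$x_0+p+[0,2^{-n})^D$ meets $B(x,2^{-j})$. Its diameter is at most
$3\sqrt D\,2^{-j}$.
\end{itemize}
The separation of $S_1$ exceeds $\diam(S_2+S_3)$, and that of $S_2$
exceeds $\diam(S_3)$. Hence addition is injective on
$S_1\times S_2\times S_3$, and it takes values in $P_{r+4}$. Since
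$m(B(x,2^{-j}))\lesssim|S_3|2^{-ns}$, inequality \eqref{eq:size}
gives \eqref{eq:count}.

We now fix $C_0$ so that $L$ dominates $r$ and all the quantities
$Ck^7$ above. Let $a_0+2\le j\le b_0-\log_2r$. If $q>s$, then
\eqref{eq:count} with $a=a_0$, together with
$\cN_{a_0}(F)\gtrsim\|m\|2^{a_0s}$, yields
$$\theta_m(x,j)\lesssim e^{2L}\,2^{-(q-s)(j-a_0)}.$$
If $q<s$, then by \eqref{eq:near} the set $F\cap B(x,2^{-j})$ is
covered by $C2^{(b_0-j)q}$ balls of radius $2^{-b_0}$, whence
$$\theta_m(x,j)\lesssim2^{-(s-q)(b_0-j)}.$$

Let $h=\lceil C_1L\rceil$ with $C_1$ large. Replace each interval
$[a_0,b_0]$ of the splitting by $[a,b]=[a_0+h,b_0-h]$, which may be
empty, and declare all the removed scales to be break scales. Label a
nonempty $[a,b]$ thin if $q\ne s$ and flat if $q=s$. The last two
displays give \eqref{eq:thin}. Inequalities \eqref{eq:near} and
\eqref{eq:count} give \eqref{eq:flat1} and \eqref{eq:flat2}.\qed

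\subsection{Decomposition of an Arbitrary Measure}\label{sub:dec}
Fix $\mu\in\cM_s$, a level $k$, and a finest scale $N\ge1$. We go
through the scales $j=N,N-1,\dots,0$. At scale $j$, as long as the
remaining part of $\mu$ has $\cE_j\ge2^{-k}$, we remove from it a piece
of depth $j$ by Proposition~\ref{prop:piece}. This produces at most
$e^L$ pieces $m_i=\mu|_{F_i}$ of depths $n_i$. We may take the $F_i$ to
be disjoint, because \eqref{eq:flat1} and \eqref{eq:flat2} persist
when $F$ is replaced by a smaller set carrying $m$.

Let $n(x)=n_i$ on $F_i$, and $n(x)=-1$ elsewhere. The \emph{structured}
and \emph{uniform} parts of $\mu$ at scale $j$ are
$$\mu^{\st}_j=\mu|_{\{n\ge j\}},\qquad\mu^{\un}_j=\mu|_{\{n<j\}}.$$
Let $\mu_j^{\thn}$ be the sum of the pieces for which $j$ is a thin
scale. By construction and by \eqref{eq:thin},
\begin{equation}\label{eq:dec}
\cE_j(\mu_j^{\un})<2^{-k}\quad\text{and}\quad
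\sup_x\theta_{\mu_j^{\thn}}(x,j)\le e^{-L}\le2^{-k}
\qquad(0\le j\le N).
\end{equation}
When several levels are in use we write $n^{(k)}$, $\mu^{\st}_{k,j}$
and $\mu^{\un}_{k,j}$. None of the constants below depends on $N$.

\subsection{An Entropy Lemma for Flat Intervals}
Let $[a,b]$ be a flat interval of a piece $m$, with subspace $W$. Fix
orthonormal coordinates in $W$ and in $W^\perp$. For $a\le j\le b$, let
$\cR_j$ be the partition of $\RR^D$ into products of a dyadic cube of
side $2^{-j}$ in $W$ and a dyadic cube of side $2^{-a}$ in $W^\perp$.
By \eqref{eq:flat1},
\begin{equation}\label{eq:diam}
\diam(F\cap R)\le(\sqrt d+1)2^{-j}\quad\text{for all }R\in\cR_j.
\end{equation}
For a nonzero measure $m'\le m$ define
$$H_j(m')=\sum_{R\in\cR_j}m'(R)\log\big(2^{jd}m'(R)\big).$$
We also fix an integer $h_0=h_0(D)$ with $2^{h_0}\ge3\sqrt D$.

\begin{lemma}\label{lem:ent}
The numbers $H_j(m')$ are nondecreasing in $j$, and
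\begin{equation}\label{eq:budget}
H_b(m')-H_a(m')\le\|m'\|\big(CL+\log(1/\|m'\|)\big).
\end{equation}
Let $a\le u\le v\le b$ and
$\Delta=\big(2\|m'\|(H_v(m')-H_u(m'))\big)^{1/2}$. Then the following
hold.
\begin{enumerate}
\item[(a)] If $\pi_W\xi\ne0$, then
$|\widehat{m'}(\xi)|\le\Delta+C\|m'\|\big(2^{-v}|\xi|+2^u/|\pi_W\xi|\big)$.
\item[(b)] There is a measure $m''\le m'$ with $\|m'-m''\|\le\Delta$
such that $\theta_{m''}(y,j)\lesssim\theta_{m'}(y,u-h_0)$ for all
$y\in\RR^D$ and $j\in[u,v]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $R\in\cR_j$ with $j\ge u$, let $R^*$ be the box of $\cR_u$
containing $R$. For $R\in\cR_v$ put $\bar m(R)=2^{-(v-u)d}m'(R^*)$.
Then
$$H_v-H_u=\sum_{R\in\cR_v}m'(R)\log\frac{m'(R)}{\bar m(R)}\,.$$
This relative entropy is nonnegative, and Pinsker's inequality gives
$\sum_R|m'(R)-\bar m(R)|\le\Delta$.

By \eqref{eq:flat2} and \eqref{eq:diam}, we have
$H_b\le\|m'\|\log(Ce^L2^{ad}/\cN_a(F))$. Since $F$ meets at most
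$C\cN_a(F)$ boxes of $\cR_a$, Jensen's inequality gives
$H_a\ge\|m'\|\log(c2^{ad}\|m'\|/\cN_a(F))$. This proves
\eqref{eq:budget}.

For (a), choose in each $R^*$ that meets $F$ a translate $\Pi$ of $W$
through a point of $F\cap R^*$. For each $R\in\cR_v$ inside $R^*$,
spread the mass $m'(R)$ uniformly over the $d$-cube $R\cap\Pi$. By
\eqref{eq:flat1} this moves mass by at most $C2^{-v}$, so the Fourier
transform at $\xi$ changes by at most $C\|m'\|2^{-v}|\xi|$. Replacing
the masses $m'(R)$ by $\bar m(R)$ changes it by at most $\Delta$. The
resulting measure is a sum of uniform measures on $d$-cubes of side
$2^{-u}$ parallel to $W$. Its Fourier transform is therefore at most
$C\|m'\|2^u/|\pi_W\xi|$ in modulus.

For (b), multiply $m'$ on each $R\in\cR_v$ by
$\min(1,\bar m(R)/m'(R))$. The resulting measure $m''$ satisfies
$\|m'-m''\|\le\Delta$, and $m''(R)\le2^{-(j-u)d}m'(R^*)$ for all
$R\in\cR_j$ with $u\le j\le v$. The ball $B(y,2^{-j})$ meets boundedly
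many $R\in\cR_j$. If it meets $F\cap R$, then
$F\cap R^*\subset B(y,2^{h_0-u})$ by \eqref{eq:diam}. This proves (b).
\end{proof}

\section{The Proof of Theorem~\ref{thm:energy}}\label{sec:energy}
The next lemma says that, seen from a typical point of a piece, every
measure of $d$-growth is nearly flat.

\begin{lemma}\label{lem:carl}
Let $m$ be a piece of level $k$ and depth $n$, and let
$\sigma\in\cM_d$.
\begin{enumerate}
\item[(a)] The sum of $\int\theta_\sigma(x,j)\di m(x)$ over all break
and thin scales $j$ is $\lesssim L^2\|m\|$.
\item[(b)] If $[a,b]$ is a flat interval with subspace $W$ and $l\ge1$
is an integer, then
$$\sum_{j=a}^b2^{jd}\,(m\times\sigma)\big\{(x,y):|x-y|\le2^{-j},\
\dist(y-x,W)>2^{-j-l}\big\}\lesssim lL\|m\|.$$
\item[(c)] $\int J_\sigma(x,n)\di m(x)\lesssim L^2\|m\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each break scale contributes at most $\|m\|$. Since
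$\int\theta_\sigma\di m=\int\theta_m\di\sigma$, the thin scales
contribute at most $e^{-2L}\le\|m\|$ in total.

(b) The scales $j\ge b-l$ contribute at most $(l+1)\|m\|$. For the
others, fix $Q\in\cD_a$ meeting $F$, and let $\Pi_Q$ be the translate
of $W$ through a point of $F\cap Q$. If $x\in F\cap Q$ and $(x,y)$ is
counted at a scale $j<b-l$, then $y\in3Q$, and \eqref{eq:flat1} gives
$$2^{-j-l-1}<\dist(y,\Pi_Q)\le2^{1-j}.$$
For a given $y$ this holds for at most $l+2$ values of $j$. Hence $Q$
contributes at most $(l+2)\int_{3Q}M_Q\di\sigma$, where
$M_Q(y)=\max_{a\le j\le b}\theta_{m|_Q}(y,j)\le1$. The Vitali covering
lemma and the growth of $\sigma$ give
$\sigma\{M_Q>t\}\le5^dm(Q)/t$. Integrating this over
$e^{-L}\le t\le1$, we obtain
$$\int_{3Q}M_Q\di\sigma\le e^{-L}\sigma(3Q)+5^dL\,m(Q).$$
Now sum over $Q$ and use $e^{-L}\le\|m\|$.

(c) At break and thin scales use $\beta_\sigma^2\le\theta_\sigma$ and
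(a). At a flat scale, testing with the plane $x+W$ gives
$$\beta_\sigma^2(x,j)\le\sum_{l\ge1}4^{1-l}\,2^{jd}\,
\sigma\big\{y\in B(x,2^{-j}):\dist(y-x,W)>2^{-j-l}\big\}.$$
By (b), each of the at most $CL$ flat intervals contributes
$\lesssim L\|m\|$.
\end{proof}

Now let $\mu,\sigma,\Lambda$ be as in Theorem~\ref{thm:energy}. If
$\cE_n(\mu)\ge2^{-k}$ for an integer $k\ge1$, then
Proposition~\ref{prop:piece} and Lemma~\ref{lem:carl}(c) give
$\Lambda\lesssim L_k^2\approx k^{14}$. Together with the trivial bound
$\cE_n(\mu)\lesssim1$, this proves the theorem.\qed

\section{The Proof of Theorem~\ref{thm:proj}}\label{sec:proj}
\subsection{Notation and Preliminary Observations}
For $d$-dimensional subspaces $V,W$, let $\alpha(V,W)$ be the least
singular value of $\pi_V:W\to V$. It is also the least singular value
of the adjoint map $\pi_W:V\to W$. For $z\ne0$ and $t>0$ we have
\begin{equation}\label{eq:grass}
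\gamma\{V:|\pi_Vz|\le t\}\lesssim(t/|z|)^d,\qquad
\gamma\{V:\alpha(V,W)<t\}\lesssim t^{1/2}.
\end{equation}
The first bound is~\cite[Lemma~3.11]{Mat}. For the second, realize $V$
as the row space of a Gaussian $d\times D$ matrix $G$. Then
$\alpha(V,W)\ge s_{\min}(G|_W)/\|G\|$, and each of the events
$s_{\min}(G|_W)<t^{1/2}$ and $\|G\|>t^{-1/2}$ has probability
$\lesssim t^{1/2}$.

Fix $\mu\in\cM_d$, $\lambda\ge2$ and $N$, and carry out the
decomposition of Subsection~\ref{sub:dec} at every level $k$. At most
$CL_ke^{L_k}$ subspaces $W$ occur at level $k$. Put
$l_k=\lceil C_2(L_k+\log\lambda)\rceil$ with $C_2$ large, and define
$$\cG=\{V:\alpha(V,W)\ge2^{-l_k}\text{ for every $k$ and every $W$ of
level $k$}\}.$$
By \eqref{eq:grass}, the complement of $\cG$ has measure at most
$1/\lambda$. Define a measure on $\RR^D$ by
$$\int f\di\fm=\int_{\cG}\int_Vf(\xi)\di\xi\di\gamma(V).$$
Polar coordinates show that $\di\fm\lesssim|\xi|^{d-D}\di\xi$.
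Moreover, $\fm$-a.e.\ $\xi$ satisfies $|\pi_W\xi|\ge2^{-l_k}|\xi|$ for
every $W$ of level $k$. Let
$\Omega_j=\{\xi:2^{j-1}<|\xi|\le2^j\}$, and for $0<\kappa<1$ put
$$z_j(\kappa)=\fm\{\xi\in\Omega_j:|\hat\mu(\xi)|>\kappa\}.$$

\subsection{Reduction to Two Lemmas}
\begin{lemma}\label{lem:l2}
For every level $k$ we have
$\sum_{j=1}^N\int_{\Omega_j}|\widehat{\mu^{\st}_{k,j}}|^2\di\fm
\lesssim l_kL_k^2$.
\end{lemma}

\begin{lemma}\label{lem:few}
If $2^{-k}\le\kappa<1$, then $z_j(\kappa)\le C_3\kappa^{-4}2^{-k}$ for
all but at most $Cl_kL_k^2\kappa^{-2}$ scales $j\in[1,N]$.
\end{lemma}

We first deduce the theorem. Let $\kappa=2^{-t}$ with $t\ge1$ an
integer, and let $k_0=4t$. By Chebyshev's inequality and
\eqref{eq:dec}, after increasing $C_3$ if necessary,
$$z_j(\kappa)\le4\kappa^{-2}\int_{\Omega_j}
|\widehat{\mu^{\st}_{k_0,j}}|^2\di\fm+C_3.$$
Thus, by Lemma~\ref{lem:l2}, the terms with $z_j>2C_3$ add up to at
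most $C\kappa^{-2}l_{k_0}L_{k_0}^2$. Every other nonzero term lies in
$(C_32^{k_0-k},2C_32^{k_0-k}]$ for some $k\ge k_0$, and
Lemma~\ref{lem:few} bounds the number of terms in this range. Hence
$$\sum_{j=1}^Nz_j(2^{-t})\lesssim4^t\sum_{k\ge k_0}2^{k_0-k}l_kL_k^2
\lesssim4^t\,t^{21}\log\lambda.$$
The function $\Psi$ is increasing and
$\Psi(2^{1-t})\lesssim4^{-t}t^{-23}$. Summing over $t$, and estimating
the region $|\xi|\le1$ trivially, we get
$$\int_{|\xi|\le2^N}\Psi(|\hat\mu|)\di\fm\lesssim\log\lambda.$$
By Markov's inequality, the set of $V$ for which
$\int_{V\cap B(0,2^N)}\Psi(|\hat\mu|)>\lambda$ has measure at most
$1/\lambda+C(\log\lambda)/\lambda$. These sets increase with $N$, and
Theorem~\ref{thm:proj} follows.\qed

\subsection{The Proof of Lemma~\ref{lem:l2}}
We omit the index $k$. Let $g_j(y)=2^{jd}\exp(-\pi4^j|y|^2)$. As a
function on $V$, it has Fourier transform
$\hat g_j(\xi)=\exp(-\pi4^{-j}|\xi|^2)$. The difference
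$\hat g_j-\hat g_{j-1}$ is nonnegative, and it is at least $c$ on
$\Omega_j$. Therefore
\begin{align*}
\sum_{j=1}^N\int_{V\cap\Omega_j}|\widehat{\mu_j^{\st}}|^2\di\xi
&\lesssim\iint\sum_{1\le j\le\min(n(x),n(y))}
(g_j-g_{j-1})(\pi_V(y-x))\di\mu(x)\di\mu(y)\\
&\le2\sum_i\iint g_{n_i}(\pi_V(y-x))\di m_i(x)\di\mu(y).
\end{align*}
In the last step we telescoped the sum and used symmetry to assume
$n(x)\le n(y)$. So it suffices to show, for a piece $m$ of depth $n$,
that
$$\iint T(y-x)\di m(x)\di\mu(y)\lesssim lL^2\|m\|,\qquad\text{where }
T(z)=\int_{\cG}g_n(\pi_Vz)\di\gamma(V).$$

By \eqref{eq:grass}, $T(z)\lesssim\min(2^{nd},|z|^{-d})$. Hence the
pairs for which $z=y-x$ satisfies $|z|>1$ or $|z|\le2^{-n-1}$
contribute $\lesssim\|m\|$. Every other pair has
$2^{-j-1}<|z|\le2^{-j}$ for some $j\in[0,n]$, and then
$T(z)\lesssim2^{jd}$. By Lemma~\ref{lem:carl}(a), the break and thin
scales contribute $\lesssim L^2\|m\|$. By Lemma~\ref{lem:carl}(b), the
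pairs at flat scales with $\dist(z,W)>2^{-j-l-3}$ contribute
$\lesssim lL^2\|m\|$.

For the remaining pairs, $|\pi_Wz|\ge3\cdot2^{-j-3}$, and so every
$V\in\cG$ satisfies
$$|\pi_Vz|\ge2^{-l}|\pi_Wz|-\dist(z,W)\ge2^{-j-l-2}.$$
Since $g_n(y)\lesssim2^{-n}|y|^{-d-1}$, we obtain
$T(z)\lesssim2^{jd}\min(1,2^{l(d+1)+j-n})$. Using the growth of $\mu$
and summing over $j\le n$, we see that these pairs contribute
$\lesssim l\|m\|$.\qed

\subsection{The Proof of Lemma~\ref{lem:few}}
We again omit the index $k$. For $j\in[1,N]$, let $a_j$ be the total
mass of the pieces that have a break scale in $I_j=[j-2l,j+2l]$. Then
$\sum_ja_j\lesssim lL^2$. For any other piece of depth at least $j$,
the interval $I_j$ lies in a single thin or flat interval, because $0$
and the depth are break scales. Let $b_j$ be the sum of
$H_{j+2l}(m_i)-H_{j-2l}(m_i)$ over the pieces that are flat on $I_j$.
A piece has at most $CL$ flat intervals, so \eqref{eq:budget} gives
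$\sum_jb_j\lesssim lL^2$.

We apply Lemma~\ref{lem:ent}(a) with $[u,v]=I_j$ and sum with the
Cauchy--Schwarz inequality. For $\fm$-a.e.\ $\xi\in\Omega_j$, the
pieces that are flat on $I_j$ contribute at most
$(2b_j)^{1/2}+C2^{-l}$ to $|\hat\mu(\xi)|$. If $C_2$ is large, then
$C2^{-l}\le2^{-k}/8\le\kappa/8$.

Discard the scales with $a_j>\kappa/8$ or $2b_j>\kappa^2/16$. There
are at most $ClL^2\kappa^{-2}$ of them. At any other scale,
$|\hat\mu(\xi)|>\kappa$ implies
$|\widehat{\mu_j^{\un}}(\xi)+\widehat{\mu_j^{\thn}}(\xi)|>\kappa/2$ for
$\fm$-a.e.\ $\xi\in\Omega_j$. By \eqref{eq:small} and \eqref{eq:dec},
both of these measures have $\cE_j\lesssim2^{-k}$. Chebyshev's
inequality in $L^4$ completes the proof.\qed

\section{The Proof of Theorem~\ref{thm:conv}}\label{sec:conv}
Fix $\mu,\nu\in\cM_d$ and $N$, put $\rho=\mu*\nu$, and decompose $\mu$
at every level. The Jones function of $\rho$ is controlled on
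translates of the structured part, by Lemma~\ref{lem:carl}(c). We
first show that the uniform part contributes little density, at all
scales simultaneously.

\subsection{A Maximal Estimate}
\begin{proposition}\label{prop:max}
For every $k\ge1$,
$$\int\max_{0\le j\le N}\theta_{\mu^{\un}_{k,j}*\nu}(z,j)\di\rho(z)
\lesssim2^{-k/13}.$$
\end{proposition}
\begin{proof}
For $k\ge2$ let $\tau_{k,j}$ be the restriction of $\mu$ to
$\{n^{(k-1)}<j\le n^{(k)}\}$. The set on which $n^{(k')}<j$ for all
$k'\ge k$ is $\mu$-null, because by \eqref{eq:dec} the restriction of
$\mu$ to it has $\cE_j=0$. Hence
$\mu^{\un}_{k,j}\le\sum_{k'>k}\tau_{k',j}$, and it suffices to prove
the estimate with $\tau_{k,j}$ in place of $\mu_{k,j}^{\un}$.

Fix $k\ge2$. By a \emph{subpiece} we mean a nonzero restriction $m'$ of
a piece of level $k$ to a level set of $n^{(k-1)}$. There are at most
$2e^{2L}$ subpieces, so $\sum\|m'\|\log(1/\|m'\|)\lesssim L$. Call a
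scale \emph{special} for $m'$ if it is a break scale of the parent
piece, or if it equals the value of $n^{(k-1)}+1$ on $m'$. Put
$$w_j=\sum_{m':\,j\text{ special}}\|m'\|+
\sum_{m':\,j,\,j+1\text{ flat}}\big(H_{j+1}(m')-H_j(m')\big).$$
By \eqref{eq:budget}, $\sum_jw_j\lesssim L^2$. Let $\eta=2^{-k/12}$. A
greedy choice splits $[0,N]$ into at most $CL^2\eta^{-2}$ intervals
$[u,v]$, each of which is a single scale or satisfies
$\sum_{j=u}^vw_j\le\eta^2$. We claim that for all $z$ and all
$j\in[u,v]$,
\begin{equation}\label{eq:persist}
\theta_{\tau_{k,j}*\nu}(z,j)\lesssim\eta+
\theta_{\mu^{\un}_{k-1,u}*\nu}(z,u-h_0).
\end{equation}

This is clear if $u=v$. Otherwise, consider the subpieces whose sum is
$\tau_{k,j}$. Those with a special scale in $[u,v]$ have total mass at
most $\eta^2$. Each of the others has $n^{(k-1)}<u$, and is either thin
or flat throughout $[u,v]$. By \eqref{eq:dec}, the thin ones have total
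density at most $2^{-k}$ at scale $j$. To the flat ones we apply
Lemma~\ref{lem:ent}(b). By the Cauchy--Schwarz inequality this removes
total mass at most $\sqrt2\,\eta$, and what is left has density at
$(y,j)$ at most $C\theta_{\mu^{\un}_{k-1,u}}(y,u-h_0)$. Convolving
with $\nu$ and using \eqref{eq:small}, we obtain \eqref{eq:persist}.

Finally, \eqref{eq:cross}, H\"older's inequality and \eqref{eq:dec}
give
$$\int\theta_{\mu^{\un}_{k-1,u}*\nu}(z,u-h_0)\di\rho(z)\lesssim
\|\mu^{\un}_{k-1,u}\|_{4,u}\,\|\nu\|_{4,u}\,\|\rho\|_{2,u}
\lesssim2^{-k/4}.$$
Bounding the maximum of these terms over the intervals by their sum,
we conclude that
$$\int\max_j\theta_{\tau_{k,j}*\nu}(z,j)\di\rho(z)\lesssim
\eta+L^2\eta^{-2}2^{-k/4}\lesssim2^{-k/13}.\qedhere$$
\end{proof}

\subsection{Details of the Proof}
Let $\lambda\ge2$ and $k_0=\lceil26\log_2\lambda\rceil$. Let $G$ be the
set of $z$ such that $\theta_{\mu_{k,j}^{\un}*\nu}(z,j)\le2^{-k/26}$
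for all $k\ge k_0$ and all $j\in[0,N]$. By
Proposition~\ref{prop:max}, $\rho(\RR^D\setminus G)\lesssim1/\lambda$.

For integers $t\ge0$ and $j\in[1,N]$, put
$$G_{t,j}=\{z\in G:2^{-t-1}<\theta_\rho(z,j)\le2^{-t}\},\qquad
k=k_0+26(t+2).$$
If $z\in G_{t,j}$, then the measure $\rho'_j=\mu^{\st}_{k,j}*\nu$
accounts for at least half of $\rho(B(z,2^{-j}))$. Also,
$\beta_\rho^2(z,j)\le2^{d+2}\beta_\rho^2(z',j-1)$ for every $z'$ in
this ball. Hence
$$\beta_\rho^2(z,j)\lesssim\frac1{\rho(B(z,2^{-j}))}
\int_{B(z,2^{-j})}\beta_\rho^2(z',j-1)\di\rho'_j(z').$$
A ball of radius $2^{-j}$ is covered by boundedly many sets of diameter
$2^{-j}$, so that
$$\int_{B(z',2^{-j})}\frac{\di\rho(z)}{\rho(B(z,2^{-j}))}\lesssim1.$$
By Fubini's theorem,
$$\sum_{j=1}^N\int_{G_{t,j}}\beta_\rho^2(z,j)\di\rho(z)
\lesssim\sum_{j=1}^N\int\beta_\rho^2(z',j-1)\di\rho_j'(z')
\le\int\sum_i\int J_\rho(x+y,n_i)\di m_i(x)\di\nu(y),$$
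where the $m_i$ are the pieces of level $k$. For each $y$ we apply
Lemma~\ref{lem:carl}(c) to the translate of $\rho$ by $-y$. This shows
that the right side is $\lesssim L_k^2$.

Let $U_N$ be the partial sum of $U$ over $j\le N$. Summing over $t$
gives
$$\int_GU_N\di\rho\lesssim1+\sum_{t\ge0}2^{-\epsilon t}(k_0+t)^{14}
\lesssim_\epsilon(\log\lambda)^{14}.$$
Thus $\rho\{U_N>\lambda\}\lesssim_\epsilon\lambda^{-1}(\log\lambda)^{14}$.
Letting $N\to\infty$ proves the theorem.\qed

\subsection{Proof of Corollary~\ref{cor:sum}}
Choose nonzero $\mu,\nu\in\cM_d$ supported on $E_1$ and $E_2$, and let
$\rho=\mu*\nu$. By Theorem~\ref{thm:proj}, $\pi_V\rho$ has an $L^2$
density for almost every $V$. This gives (a).

For (b) and (c) we use a result of
Girela-Sarri\'on~\cite[Theorem~1 and Corollary~1]{GS}. In dyadic form
it implies the following. Suppose that a nonzero, compactly supported
$\sigma\in\cM_d$ satisfies
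\begin{equation}\label{eq:JW}
\sup_{x\in\RR^D}\ \sum_{j\in\ZZ}\beta_\sigma^2(x,j)\,
\theta_\sigma(x,j)<\infty.
\end{equation}
Then all singular integrals with admissible kernels are bounded on
$L^2(\sigma)$, and if $d=D-1$, then the support of $\sigma$ has
positive Lipschitz harmonic capacity. In the plane this implies
positive analytic capacity, because $\partial f$ is bounded and
analytic wherever $f$ is Lipschitz and harmonic.

By Theorem~\ref{thm:conv} with $\epsilon=1$, there is a compact
$Z\subset E_1+E_2$ with $\rho(Z)>0$ on which $U$ is bounded. Let
$\sigma=\rho|_Z$. Given $x$, let $z$ be a nearest point of $Z$. Any
ball $B(x,2^{-j})$ that meets $Z$ lies in $B(z,2^{1-j})$, and
$\theta_\sigma(x,j)\le2^{jd}$ for $j\le0$. So the sum in \eqref{eq:JW}
is $\lesssim1+U(z)$, and \eqref{eq:JW} holds.

It remains to bound the curvature. For any $d$-plane $\Pi$,
multilinearity gives
$$|(x_1-x_0)\wedge\dots\wedge(x_{d+1}-x_0)|\lesssim
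\diam(X)^d\max_i\dist(x_i,\Pi).$$
If $2^{-j-1}<\diam(X)\le2^{-j}$ and $x_0\in Q\in\cD_j$, then all
vertices of $X$ lie in $3Q$. The integral of $c^2_{\mathrm{vol}}$ over
these simplices is therefore at most a constant times
$$2^{j(d^2+d+2)}\sigma(3Q)^{d+1}\inf_\Pi\int_{3Q}\dist(y,\Pi)^2
\di\sigma(y)\lesssim\int_{3Q}\beta_\sigma^2(z,j-h_0)\,
\theta_\sigma(z,j-h_0)^d\di\sigma(z).$$
Since $\theta_\sigma\le1$, the sum over $Q$ and $j$ is finite by
\eqref{eq:JW}.\qed

\section{Other Exponents and Gauges}\label{sec:other}
\subsection{Non-integer Exponents: Proof of Theorem~\ref{thm:frac}}
Since $|\hat\mu|\le1$, we may assume $p\le4$. It suffices to bound
$\sum_{j=0}^Nx_j$ uniformly in $N$, where
$x_j=\|\mu\|_{p,j}^p\lesssim1$.

There are no flat intervals, so at level $k$ we have
$\mu=\mu_j^{\un}+\mu_j^{\thn}+\mu_j'$, where $\mu_j'$ is the sum of
the pieces that have a break at $j$. Note that
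$\sum_j\|\mu_j'\|\lesssim k^{14}$. By \eqref{eq:small}, \eqref{eq:dec}
and interpolation between $L^2$ and $L^4$,
$$x_j\lesssim2^{-k(p-2)/2}+\|\mu'_j\|^{p-1}.$$
Given $0<\eta\le1/2$, take $k=\lceil C_p\log(1/\eta)\rceil$. Then
$x_j>\eta$ forces $\|\mu_j'\|\gtrsim\eta^{1/(p-1)}$, and so
$$\#\{j:x_j>\eta\}\lesssim_p\eta^{-1/(p-1)}(\log(1/\eta))^{14}.$$
As $p-1>1$, summing over dyadic values of $\eta$ bounds $\sum_jx_j$.
The Riesz $s$-energy of $\mu*\nu$ is a constant multiple of
$\int|\hat\mu\hat\nu|^2|\xi|^{s-D}\di\xi$, so the remaining assertions
follow from the case $p=4$.\qed

\subsection{Sharpness}
One cannot take $p=2$. In Theorem~\ref{thm:proj} this is shown by any
nonzero member of $\cM_d$ on a purely unrectifiable set of finite
$\cH^d$ measure. In Theorem~\ref{thm:frac} it is shown by any
$s$-regular measure, since such a measure has infinite $s$-energy. The
growth condition cannot be relaxed either, as a standard construction
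with restricted digits shows.

\begin{proposition}
Let $0<s<D$, and let $\omega(n)\ge1$ tend to infinity. There is a
probability measure $\mu$ on a compact set $E\subset\RR^D$ such that
$\mu(B(x,2^{-n}))\lesssim\omega(n)2^{-ns}$ for all $x$ and $n\ge1$,
while every sumset $E+\dots+E$ has zero $\cH^s$ measure.
\end{proposition}
\begin{proof}
We build a set $S$ of positive integers, and write
$e(n)=sn-D|S\cap[1,n]|$. At stage $i$, put into $S$ a block of
consecutive integers ending at $b_i$, so long that $e(b_i)\le0$ and
$\log_2\omega(n)\ge i^2+s$ for all $n\ge b_i$. Then omit integers up to
the first $a_i>b_i$ with $e(a_i)\ge i^2$, and start the next block at
$a_i+1$. In this way $e(n)\le\log_2\omega(n)$ for all $n$.

Let $\mu$ be the law of $\sum_{n\in S}2^{-n}\varepsilon_n$, where the
$\varepsilon_n$ are independent and uniform on $\{0,1\}^D$, and let $E$
be its support. Then $\mu(B(x,2^{-n}))\lesssim2^{e(n)-sn}$. In a sum of
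$q$ points of $E$, a block of length $t$ contributes at most
$(q2^t)^D$ different values. The $q$-fold sumset is therefore covered
by $q^{Di}2^{sa_i-i^2}$ cubes of side $q2^{-a_i}$. Let $i\to\infty$.
\end{proof}

For this set, $E+E$ supports no nonzero member of $\cM_s$. If $s=d$,
then no projection of $\mu$ onto a $d$-plane has its Fourier transform
in any $L^p$ with $p<\infty$, since otherwise a convolution power of
it would have a density.

\section{Open and New Directions}\label{sec:open}
\subsubsection*{Sharp rates}
The exponents $1/14$ and $23$ come from the bounds in~\cite{San} and
have not been optimized. We ask whether Theorem~\ref{thm:energy} holds
with $\exp(-c\Lambda)$. In Theorem~\ref{thm:proj}, arc length on a
circle shows that the power of the logarithm must exceed $1$.

\subsubsection*{Hilbert spaces}
The estimates of~\cite{LW1,LW2} do not depend on the ambient
dimension, while ours do. Theorem~\ref{thm:conv} makes sense in a
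Hilbert space, and we do not know whether it holds there.

\subsubsection*{Vitushkin's question}
Suppose that two distant parts of a planar set have overlapping
shadows at a coarse scale, and that these shadows become disjoint at a
finer scale in many directions. This suggests that the shadows are
nearly periodic, and Theorem~\ref{thm:energy} limits how much curvature
a measure with nearly periodic shadows can have. We have not been able
to turn this heuristic into a proof that positive Favard length
implies positive analytic capacity.

\end{document}
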